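# Green functions for complex reflection groups: positivity, and conjectures of Shoji and Geck–Malle

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every complex reflection group $W\subset U(V)$ and every real Cherednik parameter, we show that $S(V)\rtimes W$ has standard modules with the orthogonality and reciprocity properties of the homology of Springer fibres. The corresponding Lusztig–Shoji equation therefore has Kostka functions in $\mathbb N[q]$, and its blocks split along Calogero–Moser families. We also prove Shoji's positivity conjecture for arbitrary symbols of $G(e,1,n)$ and $G(e,p,n)$, and the Geck–Malle formula for the number of points of a special piece in the classical types. The main tool is an inductively constructed Hermitian metric, which replaces geometric purity.

## 1. Introduction

### 1.1 The problem

Let $W\subset U(V)$ be a finite complex reflection group with degrees $d_i$, and let $A=S(V)\rtimes W$ with $\deg V=1$. Modules are graded, bounded below, and finite-dimensional in each degree. The *types* of a module $X$ are its irreducible $W$-constituents, and $[X:\chi]$ is the graded multiplicity of $\chi$. Let $L_\chi$ be the simple module of type $\chi$, and $P_\chi=S(V)\otimes\chi$ its projective cover. Put
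$$\mathbf P_{\chi\psi}=[P_\chi:\psi]=\frac1{|W|}\sum_{w}\frac{\chi(w)\overline{\psi(w)}}{\det(1-qw)} .$$

Given a preorder $\preceq$ on $\operatorname{Irr}W$, with equivalence relation $\sim$, the *Lusztig–Shoji equation* is
$$\mathbf P={}^t\mathbf K'\,\mathbf H\,\mathbf K. \tag{1}$$
Here $\mathbf K_{\chi\psi}=\mathbf K'_{\chi\psi}=\delta_{\chi\psi}$ unless $\chi\prec\psi$, and $\mathbf H_{\chi\psi}=0$ unless $\chi\sim\psi$. For a total preorder there is a unique solution over $\mathbb Q(q)$. The entries of $\mathbf K$ and $\mathbf K'$ are the *Kostka functions* $K^\pm$ ([S1, Theorem 5.4], [K2, §2]). Green functions are obtained from them by inverting $q$ and rescaling by powers of $q$.

For a Weyl group ordered by the Springer correspondence, the Kostka functions lie in $\mathbb N[q]$. Kato [K1, K2] explained this homologically, using purity of perverse sheaves. He asked for a version that includes non-geometric cases, such as the Geck–Malle conjecture [K2, Introduction]. We formulate the desired structure as follows.

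* $\Delta_\chi$ is the largest quotient of $P_\chi$ whose types are all $\succeq\chi$.
* $K_\chi$ is the largest quotient of $P_\chi$ whose types in positive degree are all $\succ\chi$.

These are Kato's $\widetilde K_\chi$ and $K_\chi$. Primes denote the analogous right modules. Left and right types are matched by the Wedderburn decomposition of $\mathbb CW$.

**Definition.** The preorder $\preceq$ is *Kostka* if $\operatorname{Tor}^A_p(K'_\psi,\Delta_\chi)$ and $\operatorname{Tor}^A_p(\Delta'_\psi,K_\chi)$ equal $\mathbb C$ when $p=0$ and $\chi=\psi$, and vanish otherwise.

An *extension* of a preorder is a preorder that retains all its strict inequalities and all its equivalences. The following consequences are formal.

**Proposition 1.** *Let $\preceq$ be Kostka.*

(a) *The modules $K_\chi,K'_\chi$ are finite-dimensional. Equation (1) is solved by $\mathbf K_{\chi\psi}=[K_\chi:\psi]$, $\mathbf K'_{\chi\psi}=[K'_\chi:\psi]$, and $\mathbf H_{\chi\psi}=[\Delta_\chi:\psi]$ for $\chi\sim\psi$. Thus $\mathbf K,\mathbf K'$ have entries in $\mathbb N[q]$, and $\prod_i(1-q^{d_i})\mathbf H$ has entries in $\mathbb Z[q]$.*

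(b) *$\Delta_\chi$ has a separated filtration by shifts of the $K_\psi$ with $\psi\sim\chi$. The module $P_\chi$ has a finite filtration in which $\Delta_\psi$ has graded multiplicity $[K'_\psi:\chi]$. Given an upper set $U$, it can be chosen so that the layers with $\psi\in U$ form the largest quotient $P^U_\chi$ with types in $U$.*

(c) *The minimal resolution of $K_\chi$ involves only $P_\psi$ with $\psi\preceq\chi$. The higher terms of that of $\Delta_\chi$ involve only $\psi\prec\chi$. In particular, $\operatorname{Ext}^\bullet_A(K_\chi,K_\psi)=0$ unless $\psi\preceq\chi$.*

(d) *Every extension of $\preceq$ is Kostka, with the same modules.*

A total Kostka preorder therefore gives a semiorthogonal Kostka system in the sense of [K2].

### 1.2 New results

Let $c$ be a conjugation-invariant function on the reflections of $W$ with $c(s^{-1})=\overline{c(s)}$. The central element $z=\sum_sc(s)s$ acts on $\chi$ by a real scalar $c(\chi)$. This scalar is constant on Calogero–Moser families, whose definition is recalled in §5.

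**Theorem A.** *For any $W$ and $c$, put $\chi\preceq\psi$ if $c(\chi)<c(\psi)$, or if $\chi,\psi$ lie in the same Calogero–Moser family. This preorder is Kostka.*

Next let $e\ge2$. The irreducible characters of $G(e,1,n)$ are labelled by $e$-partitions $\alpha=(\alpha^{(k)})_{k\in\mathbb Z/e}$ of $n$. Fix real numbers $r\geq1$ and $s_k$. Give the box in row $i$ and column $j$ of $\alpha^{(k)}$ the value
$$g(k,i,j)=j-ri+s_k .$$
Put $\alpha\preceq_{r,s}\beta$ if, for every real $y$, $\beta$ has at least as many boxes of value $>y$ as $\alpha$.

**Theorem B.** *The preorder $\preceq_{r,s}$ is Kostka for $G(e,1,n)$. If $p\mid e$ and $s_{k+e/p}=s_k$ for all $k$, the preorder it induces on $\operatorname{Irr}G(e,p,n)$ by restriction of characters is also Kostka.*

Shoji's symbols [S1, S2, S4] correspond to integral $r$ and $s_k$. The symbol of $\alpha$ has entries $\alpha^{(k)}_i-ri+s_k$ for $1\le i\le m_k$, with $m_k$ large. Two symbols are *similar* if they have the same multiset of entries.

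For integral $y$, the number of boxes of value $>y$ is $\sum_\lambda(\lambda-y)_+$, summed over the entries, plus a term independent of $\alpha$. So $\preceq_{r,s}$ is the dominance order on sorted symbols, and its equivalence relation is similarity. Shoji's function $a=\sum_{\{\lambda,\lambda'\}}\min(\lambda,\lambda')+\text{const}$ strictly decreases along this order. His total orders on similarity classes are therefore extensions of $\preceq_{r,s}$, and Proposition 1 gives the following.

**Corollary (Shoji's conjecture).** *For all symbols with $r\ge1$, the Kostka functions $K^\pm$ of $G(e,1,n)$ and $G(e,p,n)$ lie in $\mathbb N[q]$. They are independent of the total order used to define them, and are triangular for the dominance order on symbols.*

For the conjecture see [S1] and [S2, §4]. The independence question is raised in [S4, Remarks 3.11].

Finally, let $W$ be the Weyl group of a split simple group $\mathbf G$ over $\mathbb F_u$, of rank $n$, with $N_+$ positive roots. Put $\gamma(u)=u^{N_+-n}\prod_i(u^{d_i}-1)$. Geck and Malle [GeM] factor $\gamma(u)\mathbf P(u^{-1})$ as in (1). Their blocks are Lusztig's families, ordered by decreasing $a$-value, and their triangular factor has diagonal entries $u^{a(\chi)}$. Their middle factor is thus
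$$\lambda_{\chi\psi}(u)=\gamma(u)\,u^{-a(\chi)-a(\psi)}\,\mathbf H_{\chi\psi}(u^{-1}).$$
They conjectured that it counts the points of Lusztig's special pieces of the unipotent variety.

**Theorem C.** *Let $\mathbf G$ have type $B_n$, $C_n$ or $D_n$, with $u$ odd. For each special character $\varphi$, the associated special piece has $\lambda_{\varphi\varphi}(u)$ rational points.*

### 1.3 Earlier results, method and scope

Kato constructed Kostka systems for the generalized Springer correspondences and certain intermediate orders in type $BC$ [K2], and for the exotic nilpotent cone [K1]. The latter gives the *limit symbols* for $e=2$; see also Achar–Henderson [AH].

For general $e$, Shoji's conjecture was known for limit symbols. Positivity of $K^-$ is due to Finkelberg–Ionov, Hu and Shoji [FI, Hu, S3]. Positivity of both $K^\pm$ is due to Kato [K3], using [FKM]. The case of $r=1$ and generic $s$ is related to wreath Macdonald polynomials, whose positivity is proved in [BF]. For other reflection groups, see the computations in [GeM] and the survey [Ac]. We know of no earlier theorem covering all $W$.

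The Geck–Malle formula was verified in the exceptional types in [GeM]. Shoji [S0] verified it in the classical types for $n\le6$.

Our main tool is Lemma 4. It adapts the Laplacian method of Kostant and Garland to modules that carry no given unitary structure. We apply it to $A$ for Theorem A. For Theorem B we apply it to an affine Iwahori subalgebra, pass to a parahoric subalgebra by Nakano's vanishing theorem, and return to $A$ by the Schur–Weyl functor of [K3]. For an earlier use of Nakano's method in Lie algebra cohomology, see [Te].

We do not prove degree bounds for Kostka polynomials, so we do not address whether negative powers can occur after rescaling to Green functions. We also do not treat twisted reflection cosets.

## 2. Formal properties

These arguments are of a standard kind; compare [K1, §§3–4].

*Proof of Proposition 1.* (c) Let $F_\bullet$ be the minimal resolution of $K_\chi$, and let $S=\{\psi:\psi\not\preceq\chi\}$. We show by induction on $p$ that $F_p$ contains no $P_\psi$ with $\psi\in S$. This is clear for $p=0$. For $\psi\in S$, the kernel $R$ of $\Delta'_\psi\to L'_\psi$ has types in $S$. So for $p\geq1$,
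$$\operatorname{Tor}_p(L'_\psi,K_\chi)\hookrightarrow\operatorname{Tor}_{p-1}(R,K_\chi)=0,$$
because $R\otimes_AF_{p-1}=0$. For $\Delta_\chi$, take $S=\{\psi:\psi\not\prec\chi\}$ and use the kernel of $K'_\psi\to L'_\psi$, whose types lie in $S\setminus\{\chi\}$.

(d) By (c), the relations of $\Delta_\chi$ have types $\prec\chi$, and those of $K_\chi$ have types $\preceq\chi$. These modules thus satisfy the definitions for any extension. The same holds for right modules.

For (a) and (b), we may now extend $\preceq$ to a total preorder with the same equivalence classes, keeping $U$ an upper set.

(a) Invariants of positive degree kill the generator of $K_\chi$, so $K_\chi$ is finite-dimensional. If $[X]$ denotes the row vector of multiplicities, the graded Euler characteristic of $\operatorname{Tor}_\bullet(Y,X)$ is $[X]\,\mathbf P^{-1}\,{}^t[Y]$. With $\boldsymbol\Delta=([\Delta_\chi:\psi])$, the definition therefore gives $\mathbf P={}^t\mathbf K'\boldsymbol\Delta$.

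By (c) and its right-hand version, $\operatorname{Tor}_\bullet(K'_\psi,K_\chi)=0$ unless $\chi\sim\psi$. So $\mathbf K\mathbf P^{-1}\,{}^t\mathbf K'$ is block diagonal. Its inverse $\mathbf H$ satisfies $\boldsymbol\Delta=\mathbf H\mathbf K$. This gives (1) and the formula for $\mathbf H$. The last assertion holds because $\mathbf K^{-1}$, $\mathbf K'^{-1}$ and $\prod(1-q^{d_i})\mathbf P$ have entries in $\mathbb Z[q]$.

(b) Filter $\Delta_\chi$ by the submodules generated by the types $\sim\chi$ in degrees $\ge j$. The associated graded module is a quotient of $\bigoplus_\psi\mathbf H_{\chi\psi}K_\psi$. It equals that sum because $\boldsymbol\Delta=\mathbf H\mathbf K$.

Choose primitive idempotents $\pi_\psi\in\mathbb CW$. For an equivalence class $O$, put $\pi=\sum_{\psi\in O}\pi_\psi$, and let $\bar A$ be the quotient of $A$ by the ideal generated by the $\pi_\psi$ with $\psi\prec O$. As $O$ varies, the modules $\bar A\pi\bar A\pi_\chi$ are the layers of a filtration of $P_\chi$. The space of generators of type $\psi\in O$ in this layer is
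$$\pi_\psi\bar A\pi_\chi\big/\pi_\psi\bar A_{>0}\pi\bar A\pi_\chi=K'_\psi\pi_\chi .$$
So the layer is a quotient of $\bigoplus_{\psi\in O}[K'_\psi:\chi]\Delta_\psi$. Equality follows from $\mathbf P={}^t\mathbf K'\boldsymbol\Delta$. ∎

Let $f:\operatorname{Irr}W\to\mathbb R$. For $x\le f(\chi)$, let $X(\chi,x)$ be the largest quotient of $P_\chi$ whose types in positive degree satisfy $f>x$. The Koszul homology $H_p(V,X)$ is the space of generators of the $p$-th term of the minimal resolution of $X$. Consider the following condition.

> **(V)** For all $\chi$, all $x\le f(\chi)$ and all $p\ge1$, every type of $H_p(V,X(\chi,x))$ satisfies $f\le x$. The same holds for right modules.

**Lemma 2.** *If (V) holds, the total preorder defined by $f$ is Kostka.*

*Proof.* We have $K_\chi=X(\chi,f(\chi))$ and $\Delta_\chi=X(\chi,f(\chi)-\epsilon)$ for small $\epsilon>0$. If $f(\psi)\ge f(\chi)$, compute $\operatorname{Tor}(K'_\psi,\Delta_\chi)$ from the resolution of $\Delta_\chi$. Only the term $P_\chi$ contributes, and it gives $\mathbb C^{\delta_{\chi\psi}}$. If $f(\psi)<f(\chi)$, use the resolution of $K'_\psi$; no term contributes. The other Tor group is symmetric. ∎

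**Lemma 3.** *Let $\le$ be a Kostka extension of $\preceq$. If its modules $\Delta_\chi,\Delta'_\chi$ have only types $\succeq\chi$, then $\preceq$ is Kostka, with the same modules.*

*Proof.* The types of $K_\chi$ in positive degree are $\succeq\chi$ and $>\chi$, hence $\succ\chi$. So the modules for $\le$ satisfy the definitions for $\preceq$. ∎

## 3. The positivity lemma

Let $\mathfrak n=\bigoplus_{d\ge1}\mathfrak n_d$ be a graded Lie algebra with finite-dimensional pieces, on which a compact group $\Gamma$ acts by graded automorphisms. In this section a *module* is a $\Gamma$-equivariant graded $\mathfrak n$-module $M=\bigoplus_{d\ge0}M_d$ with finite-dimensional pieces. A *metric* is a $\Gamma$-invariant Hermitian inner product for which different degrees are orthogonal.

Fix a metric on $\mathfrak n$ and a homogeneous orthonormal basis $\xi_a$. Let $x_a$ be the action of $\xi_a$ on $M$. Let $\varepsilon_a$ be exterior multiplication by $\xi_a$, and $\iota_a=\varepsilon_a^*$. The homology $H_\bullet(\mathfrak n,M)$ is computed by $C_p=M\otimes\bigwedge^p\mathfrak n$, with
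$$\partial=\sum_ax_a\otimes\iota_a+1\otimes\partial_0,\qquad\partial_0(\xi\wedge\eta)=[\xi,\eta].$$

A function $Z:\operatorname{Irr}\Gamma\to\mathbb R$ acts on every representation of $\Gamma$, by the scalar $Z(\chi)$ on the $\chi$-isotypic part. Given a metric on $M$, put
$$\square=\partial\partial^*+\partial^*\partial,\qquad D=\square-Z,\qquad D_p=D|_{C_p}.$$
Call $Z$ *admissible* if, for every module with a metric, $D$ has the form
$$D=D_0\otimes1+\sum_{a,b}F_{ba}\otimes\varepsilon_b\iota_a \tag{2}$$
for some operators $F_{ba}$ on $M$. Write $F=D_1-D_0\otimes1$ for the corresponding operator on $M\otimes\mathfrak n$.

**Lemma 4.** *Let $Z$ be admissible and $Z(\chi)\ge0$. Let $M$ be the largest quotient of $U(\mathfrak n)\otimes\chi$ such that $Z>0$ on $M_{>0}$. Then $M$ has a metric with $F\ge0$. Moreover, $Z\le0$ on $H_p(\mathfrak n,M)$ for all $p\ge1$.*

*Proof.* The relations of $M$ are generated by types with $Z\le0$. So $Z\le0$ on $H_1(\mathfrak n,M)$.

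We construct the metric degree by degree, starting with any metric on $M_0$. For $d>0$, the degree $d$ part of $C_1$ involves only $M_{<d}$, and $\partial$ maps it onto $M_d$. The quotient metric on $M_d$ gives $\partial\partial^*=1$. Multiply this metric on each isotypic component by the positive number $Z$. Then $\partial\partial^*=Z$ on $M_d$. Hence
$$D_0=0\ \text{ on }M_{>0},\qquad D_0=-Z\le0\ \text{ on }M_0. \tag{3}$$

Regard $C_p$ as the alternating tensors in $M\otimes\mathfrak n^{\otimes p}$. By (2), $D_p$ is the restriction of
$$\sum_{i=1}^pD_1^{(i)}-(p-1)D_0, \tag{4}$$
where $D_1^{(i)}$ is $D_1$ acting on $M$ and the $i$-th tensor factor.

We prove by induction on $d$ that $D_p\ge0$ in total degree $d$, for all $p\ge1$. There is nothing to prove for $d=0$.

Let $p\ge2$. Since $\mathfrak n$ is positively graded, each $D_1^{(i)}$ in (4) involves $D_1$ only in degrees $<d$. So $D_p\ge0$ in degree $d$, by induction and (3).

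Now let $p=1$. The operator $D$ commutes with $\partial$ and $\partial^*$. It therefore preserves the orthogonal decomposition
$$C_1=\operatorname{im}\partial^*\oplus\operatorname{im}\partial\oplus\ker\square$$
in degree $d$.

* On the first summand, $D_1\partial^*=\partial^*D_0=0$ by (3).
* On the second, the eigenvalues of $D_1$ are eigenvalues of $D_2$ in degree $d$, which we have just shown to be nonnegative.
* The third is isomorphic to $H_1(\mathfrak n,M)_d$, and there $D_1=-Z\ge0$.

This completes the induction. It follows that $F=D_1-D_0\ge0$. Finally, on $\ker\square\cong H_p(\mathfrak n,M)$ we have $-Z=D_p\ge0$ for $p\geq1$. ∎

## 4. Two admissible functions

### 4.1 Reflection groups

Take $\mathfrak n=V$ abelian, $\Gamma=W$, and $Z(\chi)=c(\chi)-x$. Then
$$\square=\sum_ax_ax_a^*+\sum_{a,b}[x_b^*,x_a]\otimes\varepsilon_b\iota_a .$$
For a reflection $s$, the operator $s-1$ has rank one. So $s$ acts on $\bigwedge V$ as
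$$1+\sum_{a,b}\langle(s-1)\xi_a,\xi_b\rangle\,\varepsilon_b\iota_a.$$
Thus $Z=\sum_sc(s)\,s\otimes s-x$ also has the form (2), and $Z$ is admissible.

The anti-automorphism of $A$ that fixes $V$ and inverts $W$ turns right modules into left modules. It replaces $c(s)$ by $c(s^{-1})$. Lemma 4 therefore gives:

**Proposition 5.** *The function $\chi\mapsto c(\chi)$ satisfies (V).*

### 4.2 Affine Lie algebras

Let $e,m\ge2$ and $N=em$. Put $E=\bigoplus_{k\in\mathbb Z/e}E_k$ with $E_k=\mathbb C^m$, and $G=\prod_kGL(E_k)$. Let $B\supset T$ be its upper triangular and diagonal subgroups, and $\mathfrak n_G$ the nilradical of $\operatorname{Lie}B$. Define
$$\mathfrak u_j=\{at^j: a\in\mathfrak{sl}(E),\ aE_k\subset E_{k+j}\text{ for all }k\},\qquad\mathfrak u=\bigoplus_{j\ge1}\mathfrak u_j,\qquad\mathfrak n=\mathfrak n_G\ltimes\mathfrak u .$$

Then $\mathfrak n$ is the positive part of the Kac–Moody algebra $\widehat{\mathfrak g}$ of type $A^{(1)}_{N-1}$. Its Chevalley generators are the simple root vectors of $\mathfrak n_G$ and the lowest weight vectors of the spaces $\operatorname{Hom}(E_k,E_{k+1})t$. The subalgebra $\mathfrak u$ is the nilradical of a parabolic subalgebra, and is generated by $\mathfrak u_1$.

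Grade $\mathfrak n$ by height, denoted $\operatorname{ht}$. Use the standard metric $\langle at^i,bt^j\rangle=\delta_{ij}\operatorname{tr}(ab^*)$. Let $\Gamma$ be the maximal compact subgroup of $T$, so that types are weights in $\mathbb Z^N$. For a fixed weight, the height and the $t$-degree determine each other.

For a positive root $\alpha$ of $G$, let $\xi_\alpha$ be the corresponding matrix unit. If $X$ is a $B$-module with a $\Gamma$-invariant inner product, extend the action of $\operatorname{Lie}B$ to a linear map $\sigma:\operatorname{Lie}G\to\operatorname{End}X$ by $\sigma(\xi_\alpha^*)=x_\alpha^*$. Put
$$\Theta_{\beta\alpha}=[x_\beta^*,x_\alpha]-\sigma([\xi_\beta^*,\xi_\alpha]).$$

**Lemma 6.** *For all $R\in\mathbb R$ and $\theta\in\mathbb R^N$, the function $Z(\nu)=R-\frac12|\nu-\theta|^2$ is admissible. For positive roots $\alpha,\beta$ of $G$,*
$$F_{\beta\alpha}=\Theta_{\beta\alpha}+\delta_{\alpha\beta}\bigl(\operatorname{ht}\alpha-(\theta,\alpha)\bigr). \tag{5}$$

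*Proof.* Since $\partial_0\varepsilon_a+\varepsilon_a\partial_0=\operatorname{ad}\xi_a$, we have
$$\square=\sum_ax_ax_a^*+\sum_{a,b}[x_b^*,x_a]\otimes\varepsilon_b\iota_a+\sum_a\bigl(x_a^*\otimes\operatorname{ad}\xi_a+x_a\otimes(\operatorname{ad}\xi_a)^*\bigr)+1\otimes\square_0,$$
where $\square_0$ is the Laplacian of $\partial_0$.

By the Kostant–Garland–Kumar formula [Ku, §3.4], $\square_0$ acts on vectors of height $h$ and weight $\gamma\in\mathbb Z^N$ in $\bigwedge\mathfrak n$ by $h-\frac12|\gamma|^2$. On their tensor product with the $\mu$-weight space of $M$, we get
$$\square_0-Z=-Z(\mu)+h+(\mu-\theta,\gamma).$$
The quadratic terms in $\gamma$ have cancelled. Now $h$, $\gamma$, $\operatorname{ad}\xi_a$ and $(\operatorname{ad}\xi_a)^*$ all act as derivations preserving exterior degree. This proves (2).

For (5), use $\langle[\xi_a,\xi_\alpha],\xi_\beta\rangle=\langle\xi_a,[\xi_\beta,\xi_\alpha^*]\rangle$. It shows that the third sum contributes $-\sigma([\xi_\beta^*,\xi_\alpha])$ when $\alpha\ne\beta$, and zero when $\alpha=\beta$. In the latter case $(\mu,\alpha)=-\sigma([\xi_\alpha^*,\xi_\alpha])$. ∎

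## 5. Linkage and the proof of Theorem A

In both settings of §4, suppose $Z(\chi)=0$ and put $P=U(\mathfrak n)\otimes\chi$. We make $P$ a lowest weight Verma module over an algebra $\mathbb H$ with an antilinear anti-involution $*$, in such a way that
$$\sum_a\xi_a\xi_a^*=Z\quad\text{on }P. \tag{6}$$
Here $\xi_a^*$ is an element of $\mathbb H$, and it kills $P_0$.

*Reflection groups.* Let $\mathbb H$ be the rational Cherednik algebra at $t=0$ [EG]. It is generated by $A$ and commuting elements $v^*$, depending antilinearly and $W$-equivariantly on $v\in V$, with
$$[v^*,v']=\sum_sc(s)\langle(s-1)v',v\rangle\,s.$$
Put $w^*=w^{-1}$. By the PBW theorem of [EG], $P$ is a Verma module. The relations show that $\sum_a\xi_a\xi_a^*-z$ is central, which gives (6).

The degree zero part of the centre of $\mathbb H$ acts on $P_\chi$ by a character. The *Calogero–Moser families* are the sets of $\chi$ sharing this character [Go].

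*Affine algebras.* Let $\mathbb H=U(\widehat{\mathfrak g})$. Give $P$ the lowest weight $\rho+(\chi-\theta)$, where $\chi-\theta$ is regarded as a weight of level zero. Then (6) is the formula for the Casimir operator.

**Lemma 7.** *Let $Z(\chi)=0$, and let $M$ be an equivariant graded $\mathfrak n$-module quotient of $P$ on which $Z\ge0$. Let $\psi$ be a type of $M$ with $Z(\psi)=0$.*

(i) *In the reflection group case, $\psi$ and $\chi$ lie in the same Calogero–Moser family.*

(ii) *In the affine case, $\psi-\theta\in\mathfrak S_N(\chi-\theta)$.*

*Moreover, if $Z>0$ on $M_{>0}$, then $M$ embeds as a graded $\Gamma$-module in the simple graded quotient $\mathbb L(\chi)$ of the $\mathbb H$-module $P$.*

*Proof.* Let $P^\vee$ be the graded antidual of $P$, made into an $\mathbb H$-module through $*$. Identity (6) holds on it. Its submodule generated in degree zero is $\mathbb L=\mathbb L(\chi)$. This submodule carries a contravariant Hermitian form $(\,,)$ that is positive in degree zero.

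No nonzero vector of positive degree in $P^\vee$ is killed by all the $\xi_a^*$. The subspace $Y=M^\vee\subset P^\vee$ is stable under the $\xi_a^*$, and is isomorphic to $M$ as a graded $\Gamma$-module.

Let $d\le\infty$ be the least positive degree in which $M$ has a type with $Z=0$. We claim that for $j<d$, the space $Y_j$ lies in $\mathbb L$ and the form is positive definite on it. Let $0<j<d$, and let $0\ne y\in Y_j$ have type $\eta$. By induction and (6),
$$Z(\eta)\,y=\sum_a\xi_a(\xi_a^*y)\in\mathbb L,\qquad Z(\eta)(y,y)=\sum_a(\xi_a^*y,\xi_a^*y)>0 .$$
This proves the claim. The case $d=\infty$ gives the last assertion of the lemma.

Now let $0\ne y\in Y_d$ have type $\psi$ with $Z(\psi)=0$. If $y$ were in $\mathbb L$, the second formula would give $0>0$. So $y\notin\mathbb L$, while all $\xi_a^*y$ lie in $\mathbb L$. Thus $y$ gives a singular vector of type $\psi$ in $P^\vee/\mathbb L$.

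In case (i), it follows that the central characters agree.

In case (ii), we apply the Kac–Kazhdan theorem [KK, Theorem 2]. In our normalization it says that $\psi-\theta$ is obtained from $\chi-\theta$ by steps $v\mapsto v+l\bar\beta$. Here $\bar\beta$ is the finite part of a positive root, $l\ge1$, and $-2(v,\bar\beta)=l|\bar\beta|^2$. Each step is a reflection in $\mathfrak S_N$ or the identity.

It remains to treat degrees $j>d$. Let $M'\subset M$ be generated by the types with $Z=0$ in degree $d$. It is a sum of shifted modules satisfying the hypothesis of the lemma, whose generators we have just linked to $\chi$. In these modules, degree $j$ becomes $j-d<j$. For $M/M'$, the number $d$ is larger. Induction on $j$, and for fixed $j$ descending induction on $d$, finishes the proof. ∎

*Proof of Theorem A.* By Proposition 5 and Lemma 2, the total preorder defined by $c$ is Kostka. By Lemma 7, a type $\psi$ of $\Delta_\chi$ with $c(\psi)=c(\chi)$ lies in the family of $\chi$.

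For $c(\psi)=c(\chi)$ we also have $[\Delta'_\chi:\psi]=[\Delta_\psi:\chi]$. Indeed, both are the graded dimension of $\pi_\chi\bar A\pi_\psi$, in the notation of §2. So the same conclusion holds for $\Delta'_\chi$, and Lemma 3 applies. ∎

## 6. Two results on the affine algebra

We keep the notation of §4.2 and index coordinates by $(k,j)$, with $k\in\mathbb Z/e$ and $1\le j\le m$.

### 6.1 Passing to the parahoric subalgebra

Let $\mathsf V_\nu$ be the irreducible $G$-module of highest weight $\nu$. We consider $G$-equivariant $\mathfrak u$-modules, graded by $t$-degree.

**Proposition 8.** *Let $Z(\nu)=R-\frac12|\nu-\theta|^2$, where $\theta_{k,j+1}-\theta_{k,j}=\kappa$ for a constant $\kappa\in[0,1)$. Let $\lambda$ be dominant with $Z(\lambda)\ge0$. Let $Y(\lambda)$ be the largest quotient of $U(\mathfrak u)\otimes\mathsf V_\lambda$ whose constituents $\mathsf V_\nu$ in positive degree satisfy $Z(\nu)>0$. Then for $p\ge1$, every constituent $\mathsf V_\nu$ of $H_p(\mathfrak u,Y(\lambda))$ satisfies $Z(\nu)\le0$.*

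*Proof.* Let $M$ be the $\mathfrak n$-module of Lemma 4 generated by the weight $\lambda$, with the metric constructed there. It has finitely many weights. Its $t$-homogeneous pieces $M^d$ are therefore finite-dimensional $B$-modules, and they are mutually orthogonal.

*Step 1. The bundle $\mathcal E_d=G\times_B(M^d)^*$ on $G/B$ has no higher cohomology.*

We recall the curvature of a homogeneous bundle $G\times_BX^*$. View its sections as $X^*$-valued functions on the maximal compact subgroup of $G$. The Chern connection in a direction $\eta$ is the right derivative plus $\sigma_{X^*}(\eta)$. Its curvature is
$$[\sigma_{X^*}\eta,\sigma_{X^*}\eta']-\sigma_{X^*}[\eta,\eta'].$$
The holomorphic tangent space at the base point has basis $\xi_\alpha^*$, with complex conjugates $-\xi_\alpha$. The antilinear isometry $X^*\to X$ takes $\sigma_{X^*}(\eta)$ to $-\sigma_X(\eta^*)$. Under it, the Nakano curvature form becomes
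$$\sum_{\alpha,\beta}\langle\Theta_{\beta\alpha}v_\alpha,v_\beta\rangle,\qquad v_\alpha\in X.$$

For a one-dimensional $X$ of weight $\mu$, we have $\Theta_{\beta\alpha}=\delta_{\alpha\beta}(\mu,\alpha)$. The anticanonical bundle $\omega^{-1}$ corresponds to the sum of the positive roots of $G$, so it has $\Theta_{\beta\alpha}=2\delta_{\alpha\beta}\operatorname{ht}\alpha$.

By hypothesis, $(\theta,\alpha)=-\kappa\operatorname{ht}\alpha$. By (5), the Nakano form of $\mathcal E_d\otimes\omega^{-1}$ therefore has matrix
$$F_{\beta\alpha}+\delta_{\alpha\beta}(1-\kappa)\operatorname{ht}\alpha .$$
This is positive definite, since $F\ge0$ and $\kappa<1$. Nakano's theorem [De, Ch. VII] states that $H^{>0}(\omega\otimes\mathcal F)=0$ for a Nakano positive bundle $\mathcal F$ on a compact Kähler manifold. This proves Step 1.

*Step 2. Comparison of homology.*

Put $Q^d=H^0(G/B,\mathcal E_d)^*$. Each $\mathfrak u_j$ is a $G$-module, so by the tensor identity $Q=\bigoplus_dQ^d$ is a $G$-equivariant $\mathfrak u$-module. In each $t$-degree we claim that
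$$\operatorname{Hom}_G\bigl(H_p(\mathfrak u,Q),\mathsf V_\nu\bigr)\cong H^p(\mathfrak n,M^*\otimes\mathsf V_\nu)^T. \tag{7}$$

Consider the cochain complex $J^\bullet=\bigwedge^\bullet\mathfrak u^*\otimes M^*\otimes\mathsf V_\nu$. In each $t$-degree it is a finite complex of finite-dimensional $B$-modules. Since $\mathfrak n=\mathfrak n_G\ltimes\mathfrak u$, the right side of (7) is computed by the double complex $C^\bullet(\mathfrak n_G,J^\bullet)^T$. We have the standard isomorphism
$$H^i(\mathfrak n_G,J^p)^T=H^i(G/B,\,G\times_BJ^p)^G .$$
By Step 1 and the tensor identity, this vanishes for $i>0$. For $i=0$ it equals $(\bigwedge^p\mathfrak u^*\otimes Q^*\otimes\mathsf V_\nu)^G$. This proves (7).

Filter $\mathsf V_\nu$ by $B$-submodules with one-dimensional quotients. The right side of (7) is then built from subquotients of the duals of the spaces $H_p(\mathfrak n,M)_\eta$, where $\eta$ is a weight of $\mathsf V_\nu$. Since $-\theta$ is dominant, all these weights satisfy $Z(\eta)\ge Z(\nu)$.

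By Lemma 4, (7) therefore vanishes if $p\ge1$ and $Z(\nu)>0$. It also vanishes for $p=0$ in positive $t$-degree, so $Q$ is generated by $Q^0$.

*Step 3. Identification of $Q$.*

Frobenius reciprocity gives $\operatorname{Hom}_G(Q^d,\mathsf V_\nu)=\operatorname{Hom}_B(M^d,\mathsf V_\nu)$. This is nonzero for $d=0$ and $\nu=\lambda$. Whenever it is nonzero, $\nu$ is a weight of $M^d$, because every nonzero $B$-submodule of $\mathsf V_\nu$ contains the highest weight line.

Thus the constituents of $Q$ in positive degree have $Z>0$. By Step 2, its relations have $Z\le0$. So $Q$ is the largest quotient of $U(\mathfrak u)\otimes Q^0$ with $Z>0$ in positive degree. This construction is additive in $Q^0$. Hence $Y(\lambda)$ is a direct summand of $Q$, and Step 2 proves the proposition. ∎

### 6.2 Convexity

**Proposition 9.** *Let $M$ be an equivariant graded $\mathfrak n$-module generated by a vector of weight $\mu$ and degree zero. Suppose all its weights $\nu$ satisfy $|\nu-\theta|\le|\mu-\theta|$. Fix $y\in\mathbb R$ and put $b_i=\lceil\theta_i-y\rceil$. Then all its weights satisfy*
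$$\nu-b\in\operatorname{conv}\bigl(\mathfrak S_N(\mu-b)\bigr).$$

*Proof.* By truncating in high degrees, we may assume $\dim M<\infty$.

We first show that $|\nu-b|\le|\mu-b|$ for all weights $\nu$. Put $\theta_\tau=(1-\tau)\theta+\tau b$. Each $b_i-b_j$ is the floor or the ceiling of $\theta_i-\theta_j$. So a difference of two coordinates of $\theta_\tau$ that is an integer for some $\tau\in[0,1)$ is constant in $\tau$.

The functions $h_\nu(\tau)=|\mu-\theta_\tau|^2-|\nu-\theta_\tau|^2$ are affine, and nonnegative at $0$. Suppose one is negative at $1$. Then at some $\tau_0\in[0,1)$ all of them are nonnegative and a nonconstant $h_\nu$ vanishes. Lemma 7 gives
$$\nu-\theta_{\tau_0}=w(\mu-\theta_{\tau_0})\quad\text{for some }w\in\mathfrak S_N.$$
The vector $\theta_{\tau_0}-w\theta_{\tau_0}$ is then integral, so $\theta_\tau-w\theta_\tau$ is constant. Hence $\nu-\theta_\tau=w(\mu-\theta_\tau)$ for all $\tau$. This gives $h_\nu\equiv0$, a contradiction.

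We now show, for an arbitrary centre $b\in\mathbb R^N$, that the inequalities $|\nu-b|\le|\mu-b|$ imply the conclusion. We use induction on $\dim M$, and may assume that $M$ has a weight other than $\mu$.

Choose the least $\tau\in(0,1]$ such that all weights lie in the ball through $\mu$ with centre $b'=\mu+\tau(b-\mu)$. Some weight $\nu\ne\mu$ lies on its boundary. By Lemma 7, $\nu-b'\in\mathfrak S_N(\mu-b')$.

Let $M'$ be generated by a nonzero homogeneous vector of weight $\nu$. Induction applies to $M/M'$ with centre $b$, and to $M'$ with centre $b'$. For a weight $\eta$ of $M'$ it gives
$$\eta-b=(\eta-b')+(1-\tau)(\mu-b)\ \in\ \tau\operatorname{conv}\bigl(\mathfrak S_N(\mu-b)\bigr)+(1-\tau)(\mu-b).$$
This set lies in the required convex hull. ∎

## 7. Proof of Theorem B

Let $W=G(e,1,n)$ and $S(V)=\mathbb C[X_1,\dots,X_n]$. Let $1_{\mathbf k}$, for $\mathbf k\in(\mathbb Z/e)^n$, be the primitive idempotents of the diagonal subgroup. Multiplication by $X_i$ raises $k_i$ by one. Passing to right modules replaces $s_k$ by $s_{-k}$, so it is enough to treat left modules.

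### 7.1 The Schur–Weyl functor

Take $m\ge n+2$. For an $A$-module $X$, let $\Phi X$ be the sign-isotypic part, for the diagonal action of $\mathfrak S_n$, of
$$\bigoplus_{\mathbf k}E_{k_1}\otimes\cdots\otimes E_{k_n}\otimes1_{\mathbf k}X .$$
Let $at^j\in\mathfrak u$ act by $\sum_ia_{(i)}\otimes X_i^j$, where $a_{(i)}$ is $a$ on the $i$-th tensor factor. Then $\Phi L_\alpha=\mathsf V_{\alpha'}$, where $\alpha'_{k,j}$ is the length of column $j$ of $\alpha^{(k)}$.

Call the $G$-modules $\mathsf V_{\alpha'}$ *polynomial*. The following is a form of the equivalence in [K3].

**Lemma 10.** *$\Phi$ is an equivalence from graded $A$-modules to graded $G$-equivariant $\mathfrak u$-modules with polynomial constituents.*

*Proof.* For the underlying $W$- and $G$-modules this is Schur–Weyl duality. The formula for the action gives a map
$$\operatorname{Hom}_W(V\otimes X,X')\to\operatorname{Hom}_G(\mathfrak u_1\otimes\Phi X,\Phi X').$$

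Choose distinct basis vectors $v_i\in E_{k_i}$. The weight space of $\Phi X$ for the sum of their weights is identified with $1_{\mathbf k}X$. The matrix unit sending $v_i$ to an unused basis vector of $E_{k_i+1}$ acts on it as $X_i$. So the map is injective.

By the branching and Pieri rules, both sides have the same dimension for $X=L_\alpha$ and $X'=L_\beta$. It is one if $\beta$ arises from $\alpha$ by moving a box from some component $k$ to component $k+1$, and zero otherwise. So the map is bijective.

Any action of $\mathfrak u$ on $\Phi X$ therefore determines operators $X_i$. For $i\ne j$, two matrix units as above with distinct unused targets commute. Hence $X_iX_j=X_jX_i$. Since $\mathfrak u_1$ generates $\mathfrak u$, the lemma follows. ∎

### 7.2 Vanishing

Let $f(\alpha)$ be the sum of the values of the boxes of $\alpha$. The total preorder defined by $f$ is an extension of $\preceq_{r,s}$. We prove (V) for $f$.

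Suppose first that $r=1$. The sum of the non-diagonal reflections acts on $L_\alpha$ by $e\sum(j-i)$, summed over the boxes. Each number $|\alpha^{(k)}|$ is the eigenvalue of a self-adjoint central combination of $1$ and the diagonal reflections. So $f$ differs by a constant from a function $c(\chi)$, and Proposition 5 applies.

Now let $r>1$. For $\nu\in\mathbb Z^N$ put
$$\tilde f(\nu)=\sum_{k,j}\Bigl((j+s_k)\nu_{k,j}-\frac r2\nu_{k,j}(\nu_{k,j}+1)\Bigr),\qquad\theta_{k,j}=\frac{j+s_k}r-\frac12 .$$
Then $\tilde f(\alpha')=f(\alpha)$. The function $Z=(\tilde f-x)/r$ has the form required in Proposition 8, with $\kappa=1/r$.

Fix $x\le f(\alpha)$ and a degree $d$. Let $\mathsf V_\nu$ occur in $U(\mathfrak u)\otimes\mathsf V_{\alpha'}$ in degree $\le d$. The positive entries of $\nu$ sum to at most $n+d$, and the negative entries sum to at least $-d$. Since $\nu$ is dominant, positive entries have $j\le n+d$ and negative entries have $j>m-d$. If $\nu$ has a negative entry, it follows that $\tilde f(\nu)\le C-m$, with $C$ independent of $m$.

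For large $m$, the module $Y(\alpha')$ is therefore polynomial in degrees $\le d$. By Lemma 10 and the two universal properties,
$$Y(\alpha')\cong\Phi X(\alpha,x)\quad\text{in degrees}\le d. \tag{8}$$

Apply this first with $x<\min f$, so that $X(\alpha,x)=P_\alpha$. By Proposition 8, for $p\ge1$ the module $H_p(\mathfrak u,\Phi P_\alpha)$ has no polynomial constituents in degrees $\le d$. Also $H_0(\mathfrak u,\Phi P_\alpha)=\Phi L_\alpha$. Applying $\Phi$ to a minimal projective resolution of any nonnegatively graded $X$ now gives
$$H_p(\mathfrak u,\Phi X)^{\rm pol}\cong\Phi H_p(V,X)\quad\text{in degrees}\le d, \tag{9}$$
where the superscript denotes the polynomial part.

For general $x$, combine (8), (9) and Proposition 8. They show that for $p\geq1$, the types of $H_p(V,X(\alpha,x))$ in degrees $\le d$ satisfy $f\le x$. Since $d$ is arbitrary, (V) holds. By Lemma 2, the total preorder defined by $f$ is Kostka.

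### 7.3 The finer order

Let $\Delta_\alpha$ be defined by $f$, and let $\beta$ be one of its types. By Lemma 3, it remains to show $\alpha\preceq_{r,s}\beta$.

Let $v$ be a highest weight vector of $\Phi\Delta_\alpha$ in degree zero, and put $M=U(\mathfrak n)v$. All types of $\Delta_\alpha$ have $f\ge f(\alpha)$, and $-\theta$ is dominant. So all weights $\nu$ of $\Phi\Delta_\alpha$ satisfy $|\nu-\theta|\le|\alpha'-\theta|$.

By PBW, $\Phi\Delta_\alpha=U(\mathfrak n_G^-)M$, where $\mathfrak n_G^-$ is opposite to $\mathfrak n_G$. Taking $\mathfrak n_G^-$-coinvariants shows that $\beta'$ is a weight of $M$.

Fix $y$ and put $b_{k,j}=\lceil\theta_{k,j}-\frac12-\frac yr\rceil$. Then $g(k,i,j)\le y$ exactly when $i>b_{k,j}$. The number of boxes of $\beta$ of value $\le y$ is thus
$$\sum_{k,j}\bigl((\beta'_{k,j}-b_{k,j})_+-(-b_{k,j})_+\bigr).$$
The sum of the positive parts of the coordinates is a convex symmetric function on $\mathbb R^N$. By Proposition 9, the displayed number is at most the corresponding number for $\alpha$. This proves Theorem B for $G(e,1,n)$.

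### 7.4 The groups $G(e,p,n)$

Let $W'=G(e,p,n)$. Tensoring with characters of $W/W'$ shifts the components of $\alpha$ by multiples of $e/p$. By hypothesis, this preserves the values of boxes. By Clifford theory, $f$ and $\preceq_{r,s}$ descend to $\operatorname{Irr}W'$.

In any $W$-module, the span of the types with $f\le x$ is the same for $W$ and for $W'$. So the restriction of $X(\alpha,x)$ is the direct sum of the modules $X(\chi,x)$ over the constituents $\chi$ of the restriction of $L_\alpha$. Koszul homology commutes with restriction. Both (V) and the conclusion of §7.3 therefore pass to $W'$, and Lemmas 2 and 3 finish the proof. ∎

## 8. Proof of Theorem C

Here $W=G(2,1,n)$ or $G(2,2,n)$, and $\mathbf K'=\mathbf K$. Normalize the Springer correspondence so that the trivial character $1$ belongs to the regular class. For a unipotent class $O$, let $\chi_O$ correspond to its trivial local system, and let $d_O$ be the dimension of its Springer fibre. We use the following known facts.

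1. Families are the similarity classes of symbols with $r=1$ and suitable $s$, and the $a$-function of these symbols is Lusztig's. The sets of characters attached to a unipotent class are the similarity classes of symbols with $r=2$ and suitable $s$; the $a$-function of these is $d_O$. In type $D$, a degenerate symbol gives two families, respectively two classes. See [L1, Ch. 4], [L2, §§12–13], [S1, S2].

2. The solution of (1) for the Springer correspondence is triangular for the closure order. In it, $\mathbf K_{\chi,1}$ equals $q^{d_O}$ if $\chi=\chi_O$, and is zero for all other $\chi$. Moreover,
$$|O(\mathbb F_u)|=\gamma(u)u^{-2d_O}\mathbf H_{\chi_O\chi_O}(u^{-1}).$$
This is the Lusztig–Shoji theorem [L3, §24].

3. The least degree in which $\chi$ occurs in $S(V)$ is at least $a(\chi)$. Equality holds for exactly one character of each family, the special one [L1]. The special characters are the $\chi_O$ for the special classes $O$.

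4. Every class lies in the closure of a unique minimal special class, and this defines the special pieces [Sp]. Two classes $O,O'$ lie in the same piece exactly when $\chi_O,\chi_{O'}$ lie in the same family [L4].

5. In types $B$ and $D$, Lusztig's families are the Calogero–Moser families for constant $c>0$ [GoM, Be].

From now on, $a$ denotes Lusztig's $a$-function.

**Two Kostka preorders.** By fact 1, Theorem B and Proposition 1(d), the total preorder by decreasing $d_O$ is Kostka. By uniqueness in (1), fact 2 and Lemma 3, so is the closure preorder.

Likewise, the total preorder by decreasing $a$ is Kostka. For these symbols, the function $f$ of §7.2 is $c(\chi)$ with $c\equiv\frac12$, up to an additive constant. So the modules are those of Theorem A. By fact 5 and Lemma 3, the following *family preorder* is Kostka:
$$\chi\preceq\psi\quad\text{if }a(\chi)>a(\psi),\text{ or if }\chi,\psi\text{ lie in one family}.$$

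**The trivial type.** For the family preorder, we claim that
$$[K_\chi:1]=\begin{cases}q^{a(\chi)}&\text{if }\chi\text{ is special},\\0&\text{otherwise.}\end{cases} \tag{10}$$

Let $\chi$ be special. Take a copy of $\chi$ in degree $a(\chi)$ of $S(V^*)$, on which $V$ acts by differentiation. The $A$-module it generates contains the constants. Its types $\eta$ in smaller polynomial degree satisfy $a(\eta)<a(\chi)$, by fact 3. After regrading, this module is a quotient of $K_\chi$. So $1$ occurs in $K_\chi$ in degree $a(\chi)$.

Conversely, Lemma 7 gives $\dim K_\chi^W\le\dim\mathbb L(\chi)^W$ for every $\chi$. The centre of $\mathbb H$ maps isomorphically onto $\pi_1\mathbb H\pi_1$, where $\pi_1$ is the averaging idempotent [EG, Theorem 3.1]. So at most one simple module with a given central character has nonzero $W$-invariants, and these are one-dimensional.

The modules $\mathbb L(\chi)$ in one family are pairwise non-isomorphic simple modules with the same central character [Go]. Hence the sum of $\dim K_\chi^W$ over a family is at most one. This proves (10).

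**Comparison.** Let $U$ be an upper set for the family preorder, and $\mathcal U$ the union of the corresponding special pieces. By facts 3 and 4, $\mathcal U$ is open in the unipotent variety. So the set $U'$ of characters attached to classes in $\mathcal U$ is an upper set for the closure preorder.

Let $I$ be the kernel of $P_1\to P_1^U$, and $I'$ the kernel of $P_1\to P_1^{U'}$. We show that $I=I'$.

* By Proposition 1(b) and (10), $I$ is generated by special types outside $U$. Each is $\chi_O$ for a special class $O\not\subset\mathcal U$, and so lies outside $U'$. Thus $I\subset I'$.
* By Proposition 1(b) and fact 2, $I'$ is generated by types $\chi_O$ with $O\not\subset\mathcal U$. By fact 4, these lie outside $U$. Thus $I'\subset I$.

Now compute the graded multiplicity of $1$ in $P_1/I$ from each of the two filtrations, using $\boldsymbol\Delta=\mathbf H\mathbf K$. With (10) and fact 2, this gives
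$$\sum_{\varphi\in U\text{ special}}q^{2a(\varphi)}\,\mathbf H^{\rm fam}_{\varphi\varphi}(q)=\sum_{O\subset\mathcal U}q^{2d_O}\,\mathbf H^{\rm Spr}_{\chi_O\chi_O}(q).$$
Put $q=u^{-1}$ and multiply by $\gamma(u)$ to obtain
$$\sum_{\varphi\in U\text{ special}}\lambda_{\varphi\varphi}(u)=|\mathcal U(\mathbb F_u)| .$$
Subtracting these identities for two upper sets that differ by one family proves Theorem C. ∎

## References

[Ac] P. Achar, *Springer theory for complex reflection groups*, RIMS Kôkyûroku 1647 (2009).

[AH] P. Achar, A. Henderson, *Orbit closures in the enhanced nilpotent cone*, Adv. Math. 219 (2008).

[Be] G. Bellamy, *The Calogero–Moser partition for $G(m,d,n)$*, Nagoya Math. J. 207 (2012).

[BF] R. Bezrukavnikov, M. Finkelberg, *Wreath Macdonald polynomials and the categorical McKay correspondence*, Camb. J. Math. 2 (2014).

[De] J.-P. Demailly, *Complex Analytic and Differential Geometry*.

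[EG] P. Etingof, V. Ginzburg, *Symplectic reflection algebras, Calogero–Moser space, and deformed Harish-Chandra homomorphism*, Invent. Math. 147 (2002).

[FI] M. Finkelberg, A. Ionov, *Kostka–Shoji polynomials and Lusztig's convolution diagram*, Bull. Inst. Math. Acad. Sin. 13 (2018).

[FKM] E. Feigin, A. Khoroshkin, I. Makedonskyi, *Parahoric Lie algebras and parasymmetric Macdonald polynomials*, arXiv:2311.12673.

[GeM] M. Geck, G. Malle, *On special pieces in the unipotent variety*, Experiment. Math. 8 (1999).

[Go] I. Gordon, *Baby Verma modules for rational Cherednik algebras*, Bull. London Math. Soc. 35 (2003).

[GoM] I. Gordon, M. Martino, *Calogero–Moser space, restricted rational Cherednik algebras and two-sided cells*, Math. Res. Lett. 16 (2009).

[Hu] Y. Hu, *Higher cohomology vanishing of line bundles on generalized Springer resolution*, Funct. Anal. Appl. 52 (2018).

[KK] V. Kac, D. Kazhdan, *Structure of representations with highest weight of infinite-dimensional Lie algebras*, Adv. Math. 34 (1979).

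[K1] S. Kato, *An algebraic study of extension algebras*, Amer. J. Math. 139 (2017).

[K2] S. Kato, *A homological study of Green polynomials*, Ann. Sci. ÉNS 48 (2015); arXiv:1111.4640.

[K3] S. Kato, *Kostka polynomials of $G(\ell,1,m)$*, arXiv:2404.06268.

[Ku] S. Kumar, *Kac–Moody Groups, their Flag Varieties and Representation Theory*, Birkhäuser, 2002.

[L1] G. Lusztig, *Characters of Reductive Groups over a Finite Field*, Princeton, 1984.

[L2] G. Lusztig, *Intersection cohomology complexes on a reductive group*, Invent. Math. 75 (1984).

[L3] G. Lusztig, *Character sheaves V*, Adv. Math. 61 (1986).

[L4] G. Lusztig, *Notes on unipotent classes*, Asian J. Math. 1 (1997).

[S0] T. Shoji, *Green functions and a conjecture of Geck and Malle*, Beiträge Algebra Geom. 41 (2000).

[S1] T. Shoji, *Green functions associated to complex reflection groups*, J. Algebra 245 (2001).

[S2] T. Shoji, *Green functions associated to complex reflection groups, II*, J. Algebra 258 (2002); arXiv:math/0105053.

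[S3] T. Shoji, *Kostka functions associated to complex reflection groups and a conjecture of Finkelberg–Ionov*, Sci. China Math. 61 (2018).

[S4] T. Shoji, *Generalized Green functions associated to complex reflection groups*, arXiv:1807.02677.

[Sp] N. Spaltenstein, *Classes unipotentes et sous-groupes de Borel*, Lecture Notes in Math. 946, 1982.

[Te] C. Teleman, *Lie algebra cohomology and the fusion rules*, Comm. Math. Phys. 173 (1995).
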